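\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pa}{\partial}
\newcommand{\bpa}{\bar\partial}
\newcommand{\ang}{{\not\negmedspace\partial}}
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\epsilon}
\newcommand{\ho}{\hat\omega}
\newcommand{\fg}{\mathfrak g}
\newcommand{\uL}{\underline L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\sB}{\mathsf B}
\newcommand{\sfp}{\mathsf p}

\begin{document}

\title[Quasilinear wave equations close to Kerr]{Global existence for quasilinear wave equations close to Kerr under the weak null condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
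We prove small data global existence for $\Box_{g(u,t,x)}u=B^{\alpha\beta}(u,t,x)\pa_\alpha u\pa_\beta u$, where $g(0,t,x)$ is any subextremal Kerr metric. No structural condition is imposed near the trapped set. Near the light cone we require only the weak null condition, up to an error that satisfies a Dini condition. An explicit family of equations shows that the Dini condition is sharp.
\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{eq}
\Box_{g(u,t,x)}u=B^{\alpha\beta}(u,t,x)\pa_\alpha u\,\pa_\beta u,\qquad u|_{t=0}=u_0,\qquad \pa_tu|_{t=0}=u_1,
\end{equation}
for a metric of the form
\[
g^{\alpha\beta}=g_K^{\alpha\beta}+uH^{\alpha\beta}(u,t,x),
\]
where $g_K$ is a Kerr metric with $|a|<M$. The slices $t=\mathrm{const}$ are spacelike and enter the black hole. Far from the black hole, $r=|x|$ is the tortoise coordinate. The behavior near the light cone is governed by two functions,
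\[
G=H^{\alpha\beta}(0,t,x)\ho_\alpha\ho_\beta,\qquad G_B=B^{\alpha\beta}(0,t,x)\ho_\alpha\ho_\beta,\qquad \ho=dr-dt.
\]

Lindblad and Tohaneanu \cite{LT1} proposed the case $a=0$, $B=0$ as a model for black hole stability. They solved it for small data under two structural hypotheses. Near the photon sphere, the first order coefficients of $\Box_g$ may depend on $\pa u$ only through a factor decaying like $t^{-1/2}$. Near the light cone, $G$ must decay like a power of $\la t-r\ra/t$. They remarked that one would prefer to assume only that $H$ and suitable derivatives of $H$ are bounded. We show that the first hypothesis can be dropped and that the second cannot, and we find its sharp replacement.

\begin{theorem}\label{rough}
Let $|a|<M$.

(i) Suppose that $H$ and $B$ are bounded and regular in the sense of Section~\ref{s:main}, and that near the light cone
\begin{equation}\label{dini}
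|G-G_B|\le\kappa(t),\qquad \int_1^\infty\kappa(t)\,\frac{dt}{t}<\infty .
\end{equation}
Then \eqref{eq} has a global solution for all small, smooth, compactly supported data, and $|u|\lesssim t^{-1+\delta}$.

(ii) For every positive nonincreasing symbol $\kappa$ for which the integral in \eqref{dini} diverges, there is a regular metric with $G=2\kappa(r)+O(r^{-2})$ such that $\Box_gu=0$ has no global solution for some arbitrarily small data.
\end{theorem}

The precise statements are Theorems~\ref{main} and~\ref{blowup}. With $U=ru$ and $s=\log t$, the asymptotic equation of \eqref{eq} is
\[
2\pa_s\pa_rU+GU\pa_r^2U+(G-G_B)(\pa_rU)^2=0 .
\]
Thus $G=G_B$ is the weak null condition of \cite{LR}, while the classical null condition is $G=G_B=0$. Part (i) does not require $G$ to decay, so the characteristics of $g$ may diverge from those of $g_K$ at a polynomial rate. For example, it applies to $\Box_{g_K}u=u\,\pa_t^2u$.

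On Minkowski space, global existence for $g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u=0$ is due to Lindblad and Alinhac \cite{L1,Al2,L2}; see also \cite{Ke}, and \cite{LOY} for the late time behavior. A loss of a small power of $t$ occurs already there. Blow-up without a null condition goes back to John \cite{J}; see \cite{Sp} for shock formation, and \cite{CP} for a Dini threshold in a semilinear problem.

On black hole backgrounds, the theorem of \cite{LT1} was extended to $|a|\ll M$ in \cite{LT2}, under the same two hypotheses, and better decay under further assumptions was obtained in \cite{Lo}. Semilinear systems with the weak null condition were treated in \cite{LT3}. The quasilinear theorems of Dafermos, Holzegel, Rodnianski and Taylor \cite{DHRT1,DHRT2} and of Hintz \cite{H2} reach the full range $|a|<M$, but assume that $g=g_K$ for large $r$. Linear estimates on dynamical perturbations of Kerr are proved in \cite{MS,H2}, and the recent preprints \cite{H3,Sz} on Kerr stability use the special structure of Einstein's equations. To our knowledge, Theorem~\ref{rough} is the first global result for \eqref{eq} on a black hole background in which $G$ need not decay.

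Three points in the proof deserve mention. First, we need an energy estimate when $g-g_K$ is not integrable in time. We use only the multiplier $\pa_t$ at the trapped set, so that only $\pa_tg$ must be integrable there. Its lack of positivity is repaired microlocally, using the red shift \cite{DR1,V} and the fact that superradiant frequencies are not trapped \cite{DRSR}. As in \cite{HV,DHRT1,MS}, lower order terms are controlled by an estimate on the exact background that loses derivatives. We transfer that estimate by duality and a truncated version of the $r^p$ multiplier of \cite{DR2}. Second, an identity for the stationary operator shows that $\pa u$ is integrable in time on compact sets, although our bound for $u$ is not. This removes the hypothesis at the photon sphere. Alternating between stationary estimates and the flat fundamental solution is an idea of \cite{MTT}. Third, near the cone we adapt the approximate eikonal function, the weight and the Hardy inequality of \cite{L2}, together with the ghost weight of \cite{Al1}.

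Our result has some limitations. We do not allow additional terms $uC^\alpha\pa_\alpha u$, so nondivergence operators with arbitrary variable coefficients are not covered. Blow-up is proved for an explicit family, not for every equation violating \eqref{dini}. We also use more derivatives than \cite{LT1}, and our energies may grow like $t^\delta$.

Section~\ref{s:back} collects notation and known estimates, and Section~\ref{s:main} states the main theorem and sets up the bootstrap. Section~\ref{s:lin} proves the linear estimate. Section~\ref{s:cone} treats the light cone, Section~\ref{s:comm} the higher order energies, and Section~\ref{s:ptw} the pointwise decay that closes the bootstrap. Section~\ref{s:blow} proves blow-up.

\section{Decay estimates on Minkowski and Kerr backgrounds}\label{s:back}

Let $\vr$ be the Boyer--Lindquist radius, $\Delta=\vr^2-2M\vr+a^2$ and $\Sigma=\vr^2+a^2\cos^2\theta$. Let $\vr_+$ be the larger root of $\Delta$. In ingoing coordinates $(\bar t,\vr,\theta,\varphi)$,
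\begin{equation}\label{kerr}
\Sigma\Box_{g_K}=\pa_\vr\Delta\pa_\vr+2a\pa_\varphi\pa_\vr+\Delta_\omega
+2(\vr^2+a^2)\pa_{\bar t}\pa_\vr+2\vr\pa_{\bar t}+2a\pa_{\bar t}\pa_\varphi+a^2\sin^2\theta\,\pa_{\bar t}^2,
\end{equation}
where $\Delta_\omega$ is the Laplacian on $\mathbb S^2$. We fix $\vr_e\in(M,\vr_+)$ and work in $\vr\ge\vr_e$. The boundary is spacelike and outgoing, so it carries no boundary condition.

Subtracting functions of $\vr$ from $\bar t$ and $\varphi$, we obtain coordinates $t,\phi$ that are the Boyer--Lindquist ones for large $\vr$, with $t=\mathrm{const}$ spacelike. Let $r(\vr)\ge1$ satisfy $r'>0$, with $r'=(\vr^2+a^2)/\Delta$ for large $\vr$. We put $x=r\omega$, where $\omega\in\mathbb S^2$ has angles $\theta,\phi$. We write $\pa=(\pa_t,\nabla)$, $\mathfrak m$ for the Minkowski metric in $(t,x)$, $\Box$ for its wave operator, and
\[
L=\pa_t+\pa_r,\quad \uL=\pa_t-\pa_r,\quad \bpa=(L,\ang),\quad p=t-r,\quad \ell=rp/t .
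\]
Here $\ang$ is the angular gradient, so that $\pa_\alpha=\ho_\alpha\pa_r+O(\bpa)$. Norms are taken over spacetime unless a time is fixed.

Let $S(r^s)$ denote time independent symbols of order $s$, and let $\eta>0$ be small. Put
\[
P_0=\sqrt{|g_K|}\,\Box_{g_K}=\pa_\alpha\fg_K^{\alpha\beta}\pa_\beta .
\]
The Boyer--Lindquist form of the metric gives
\begin{equation}\label{normal}
P_0=A(r)\Box+c(r)\Delta_\omega+S(r^{-2+\eta})\pa^2+S(r^{-2+\eta})\pa,\qquad c\in S(r^{-3+\eta}),
\end{equation}
where $A>0$, and $A=(\vr^2+a^2)/r^2$ for large $r$. Moreover $\fg_K-\mathfrak m\in S(r^{-1+\eta})$ and $\fg_K(\ho,\ho)\in S(r^{-2})$, and $\fg_K(dr,\cdot)=A\pa_r$ for large $r$.

We use the vector fields $Z=\{\pa,\Omega,S\}$, where $\Omega$ denotes the rotations and $S=t\pa_t+r\pa_r$. We write $f\in S^Z(b)$ if $|Z^jf|\le C_jb$ for all $j$. For $I=(\alpha,j,l)$ we put
\[
u_I=\pa^\alpha\Omega^jS^lu,\qquad |I|=|\alpha|+w(|j|+l),\qquad u_{\le n}=(u_I)_{|I|\le n},
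\]
where the integer $w$ is fixed below. Order the functions $\Omega^jS^lu$ first by $|j|+l$ and then by $l$. For $v=\Omega^jS^lu$, \eqref{normal} gives
\begin{equation}\label{comm}
\begin{gathered}
P_0v=\Omega^j\bigl(S+2-rA'/A\bigr)^lP_0u+\cR_v,\\
|\pa^\alpha\cR_v|\lesssim r^{-2+\eta}\Bigl(\sum|\pa\pa^{\le|\alpha|+1}v'|+\sum|\pa\pa^{\le|\alpha|}v''|\Bigr).
\end{gathered}
\end{equation}
Here $v'$ contains fewer vector fields than $v$, and $v''$ contains the same number but fewer factors $S$. Both precede $v$. The terms $v''$ come from $c\Delta_\omega$ and can be omitted for bounded $r$.

For $p\ge2$ we have the Klainerman--Sideris inequality \cite{KS}
\begin{equation}\label{KS}
\ell|\pa^2v|\lesssim|\pa v_{\le w}|+r|\Box v| .
\end{equation}
It follows from $tS\pa_tv-rS\pa_rv=t^2\pa_t^2v-r^2\pa_r^2v$ and $|\ang\pa v|\lesssim r^{-1}|\pa v_{\le w}|$. If $v$ vanishes for $p\le2$, then at fixed $t$ we have the Hardy inequalities
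\begin{equation}\label{hardy}
\|r^{-1}v\|_{L^2}\lesssim\|\nabla v\|_{L^2},\qquad
\int_{r\ge t/2}p^{-2-s}v^2dx\lesssim\int_{r\ge t/2}p^{-s}|\pa_rv|^2dx\quad(0\le s\le1).
\end{equation}

The only global input on Kerr is Price's law, in the form given in \cite[Theorem 1.2 and the remarks following it]{H1}; see also \cite{Ta,MTT,DRSR}.

\begin{theorem}
Let $|a|<M$. There is an integer $m$ such that, for every large $R$, solutions of $P_0\psi=0$ with smooth data supported in $r\le4R$ satisfy
\[
|\psi|+|\pa\psi|+1_{r\ge R}|L(r\psi)|\le C_R\la t\ra^{-1}\la t-r\ra^{-2}\|(\psi,\pa_t\psi)(0)\|_{H^m}.
\]
\end{theorem}

Let $F$ be supported in $r\le4R$, and let $\psi$ be the forward solution of $P_0\psi=F$. By Duhamel's formula and Young's inequality, for any $T$ and $R'$,
\begin{align}
\|\psi\|_{H^1(t\le T,\,r\le R')}&\le C_{R,R'}\|F\|_{H^m(t\le T)},\label{price1}\\
\sup_{r\ge R}\ \bigl\|\bigl(r\psi,\,rL(r\psi)\bigr)\bigr\|_{L^2(dt\,d\omega)}&\le C_R\|F\|_{H^m}.\label{price2}
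\end{align}
We may increase $m$, so that it also exceeds the absolute number of derivatives needed in the commutator estimate of Lemma~\ref{low}. We set $w=2m+10$.

\section{Main Theorem}\label{s:main}

Let $H$ and $B$ be smooth and symmetric. We assume that for some $0<\delta_0\le1/10$, in each region $\{t\ge0,\ r\le t+C\}$, uniformly for small $u$ and for all $j\ge0$,
\begin{equation}\label{A1}
\pa_u^jH,\ \pa_u^jB\in S^Z(1),\qquad \pa\pa_u^jH\in S^Z\bigl(\la t\ra r^{-1}\la t-r\ra^{-1/2-\delta_0}\bigr).
\end{equation}
In the region $|t-r|\le t^{1/2}$, $t\ge1$, we assume \eqref{dini} and
\begin{equation}\label{A2}
\pa G,\ \pa G_B\in S^Z(t^{-\delta_0}).
\end{equation}
Only finitely many derivatives are used. Conditions \eqref{A1} and \eqref{A2} hold for all symbols of order zero, in particular for constants.

They also hold, together with \eqref{dini}, for the equations of \cite[Section 3]{LT1}. There $B=0$, and for some $\delta'>0$ one has $H\in S^Z(1)$,
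\[
\pa H\in S^Z\bigl((t/r)^{1+\delta'}\la t-r\ra^{-1/2-\delta'}\bigr),\qquad G\in S^Z\bigl((\la t-r\ra/\la t\ra)^{\delta'}\bigr).
\]
Interpolating the bound for $\pa H$ with $\pa H\in S^Z(1)$ gives \eqref{A1} with $\delta_0=\delta'/(2+2\delta')$.

\begin{theorem}\label{main}
Let $|a|<M$ and assume \eqref{A1}, \eqref{A2} and \eqref{dini}. Let $N+1$ be a multiple of $w$ with $N+1\ge100w$, and let $\delta>0$. Suppose that the data are smooth and supported in a fixed ball, and that
\[
\ep_0=\|u_0\|_{H^{N+2}}+\|u_1\|_{H^{N+1}}
\]
is small enough. Then \eqref{eq} has a unique smooth solution in $\{t\ge0,\ \vr\ge\vr_e\}$, and
\[
\|\pa u_{\le N}(t)\|_{L^2}\lesssim\ep_0\la t\ra^\delta,\qquad
|u_{\le N/2}|\lesssim\frac{\ep_0}{\la t\ra^{1-\delta}},\qquad
|\pa u_{\le N/2}|\lesssim\frac{\ep_0\la t\ra^\delta}{r\la t-r\ra}.
\]
\end{theorem}

We first make some reductions. Multiplying by $\sqrt{|g|}$, we write the equation as
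\begin{equation}\label{div}
P_0u+P_hu=B^{\alpha\beta}\pa_\alpha u\pa_\beta u,\qquad P_h=\pa_\alpha h^{\alpha\beta}\pa_\beta,\qquad h=uH,
\end{equation}
with new coefficients $H$ and $B$. They satisfy the same hypotheses, since $G$ and $G_B$ change only by $S^Z(r^{-1+\eta})$ terms. We put $P=P_0+P_h$ and $\fg=\fg_K+h$.

We fix $\gamma=\delta_0/10$. We decrease $\delta$ so that $2^N\delta\le\gamma\delta_0$, and take $\eta=\delta/(10N^2)$. Then we choose $R$ as in Theorem~\ref{LE}, for all $k\le N$. For large $C$ and $r$ the function $r+C/r-t$ has timelike gradient, so $u$ is supported in $r\le t+O(1)$. We translate $t$ so that the data are posed at $t=t_0$, where $t_0$ is so large that $t_0^\gamma\ge10R$ and $u=0$ for $p\le2$. This does not affect the hypotheses. Constants may depend on all these choices, but not on $\ep_0$ or on the length of the time interval.

Put $\ep=\ep_0^{1/2}$ and $N_1=(N+1)/2+6w$. We make the bootstrap assumptions
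\begin{align}
|u_{\le N_1}|+\ell|\pa u_{\le N_1}|&\le\ep t^{-1+\delta},\label{B1}\\
|\pa u_{\le N_1}|&\le\ep t^{-1-\delta_0/2}\qquad(r\le t/2)\label{B2}
\end{align}
on $[t_0,T]$. By local theory they hold on $[t_0,t_0+2]$, where $u=O(\ep_0)$ in $H^{N+2}$, and the solution stays smooth as long as they hold. Theorem~\ref{energy} will give the energy bound. Theorem~\ref{decay} will give \eqref{B1} and \eqref{B2} with $C\ep_0$ in place of $\ep$. Theorem~\ref{main} then follows by continuity.

We record some consequences of \eqref{B1}. Let $\cN=P_0u$ denote the nonlinear terms in \eqref{div}, and put $\Lambda=\min(1,tr^{-1}p^{-1/2-\delta_0})$. Call a factor \emph{low} if its order is at most $N/2+1$. In any product of order at most $N$, all factors but one are low, and $|\pa u_{\le N_1}|\lesssim\Lambda$. Hence for $n\le N$
\begin{align}
|\cN_{\le n}|&\lesssim\sum_{n_1+n_2\le n}\Bigl(|u_{\le n_1}||\pa^2u_{\le n_2}|+\bigl(|\pa u_{\le n_1}|+\Lambda|u_{\le n_1}|\bigr)|\pa u_{\le n_2}|\Bigr),\label{leib}\\
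|\Box u_{\le n}|&\lesssim r^{-2+\eta}|\pa u_{\le n+w}|+|\cN_{\le n}|.\label{box}
\end{align}
Where $p\ge t^\gamma$ and $n\le N_1$, we have $r|u_{\le n}|\le\ep\ell$ and $r(|\pa u_{\le n}|+\Lambda|u_{\le n}|)\lesssim\ep$. So \eqref{KS} gives, for $n\le N_1-w$,
\begin{equation}\label{B3}
|u_{\le n}|+\ell|\pa u_{\le n}|+\ell^2|\pa^2u_{\le n}|\lesssim\ep t^{-1+\delta}\qquad(p\ge t^\gamma).
\end{equation}

\section{Local energy estimates for perturbations of Kerr}\label{s:lin}

In this section $h$ is any smooth symmetric tensor on $\{t_0\le t\le T,\ r\le t\}$ such that
\begin{equation}\label{hyp}
|\pa^{\le m}h|\le\ep t^{-3/4},\qquad\text{and}\qquad |\pa_th|\le\ep t^{-5/4},\quad|\pa h|\le\ep r^{-5/4}\quad\text{for }r\le t/2 .
\end{equation}
We use the norm
\[
\|v\|_{X_k}=\sup_t\|\pa\pa^{\le k}v(t)\|_{L^2}+\bigl\|r^{-\frac12-\eta}(\pa\pa^{\le k}v,\,r^{-1}v)\bigr\|_{L^2(r\ge R)}+\|v\|_{H^{k-m}(r\le2R)} .
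\]

\begin{theorem}\label{LE}
Let $k\ge m+1$, let $R$ be large, and let $\ep$ be small. Let $v$ be smooth and vanish near $t=t_0$ and for $p\le2$. Put $F_\alpha=\pa^\alpha P_0v+P_h\pa^\alpha v$. Suppose that $P\pa_t^jv=F^1_j+\pa_t^jF^2$ for $j\le k$, with $F^2$ supported in $r\le2R$. Then, uniformly in $T$,
\begin{equation}\label{LEest}
\|v\|_{X_k}^2\lesssim\sum_{|\alpha|\le k}\|F_\alpha\|_{L^2}^2+\|F^2\|_{H^{k+m+1}}^2+\sum_{j\le k}\mathcal I_j,
\end{equation}
where, with $z=\pa_t^jv$,
\[
\mathcal I_j=\int|F_j^1|\bigl(|\pa z|+r^{-1}|z|\bigr)+\sum_\mu\int_{r\ge t/2}\bigl|\pa_\mu h^{\alpha\beta}\pa_\alpha z\,\pa_\beta z\bigr| .
\]
\end{theorem}

Put $X=\|v\|_{X_k}$ and $Y_{-1}=\|v\|_{H^1(r\le R)}$. Let $\cS^2$ be the right side of \eqref{LEest} plus $\ep X^2+\|F^2\|_{H^{k+m+1}}X$. It suffices to prove $X\lesssim\cS$. Since $t^{-3/4}$ is square integrable,
\begin{equation}\label{crude}
\|\pa^{\le k-1}P_0v\|_{L^2}+\ep\|t^{-3/4}\pa\pa^{\le k}v\|_{L^2}\lesssim\cS .
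\end{equation}
We also use the standard energy inequality for $P\pa^\alpha v=F_\alpha+[P_0,\pa^\alpha]v$, in two ways. It propagates bounds over time intervals of bounded length. It also propagates spacetime Sobolev bounds from a shell in $\vr<\vr_+$ down to $\vr=\vr_e$, because $-\vr$ is a time function there. Each use costs an error $O(\cS)$.

We begin with two lemmas. Let $\tau,\xi$ be dual to $\bar t,\vr$, put $E=-\tau$, and let $\sfp(\zeta)=\Sigma g_K^{-1}(\zeta,\zeta)$. The field $-\pa_\vr$ is null and $\pa_{\bar t}-\pa_\vr$ is timelike, and both point to the future. So future directed null covectors satisfy $\xi\ge0$, and $E+\xi\approx|\zeta|$ for bounded $r$. By \eqref{kerr}, the Hamilton field satisfies
\[
H_\sfp E=0,\qquad H_\sfp\xi=-2\xi\bigl((\vr-M)\xi-2\vr E\bigr).
\]
Let $c_0=(\vr_e-M)/(4\vr_e)$. For $0<c\le c_0$, let $\Gamma_c$ be the set of future directed null covectors with $E\le c\xi$. For large $r$ we have $\xi\le3E$, so $\Gamma_c$ lies over a bounded range of $r$. On $\Gamma_c$,
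\begin{equation}\label{lyap}
\xi\approx|\zeta|,\qquad H_\sfp\xi\le-(\vr-M)\xi^2 .
\end{equation}
All other future directed null covectors have $E\gtrsim|\zeta|$.

The pseudodifferential operators below act in spacetime. Their symbols obey bounds that are uniform in $t$, and their kernels are supported close to the diagonal. We extend $v$ by zero, and $h$ smoothly, to $t<t_0$.

\begin{lemma}\label{low}
Let $c<c_0$ and $\vr'>\vr_e$. Let $\Pi$ have order zero and essential support over $\{t\le T-1,\ \vr\ge\vr',\ r\le R/2\}$. Suppose that this support meets $\{\sfp=0\}$ only in $\pm\Gamma_c$. Then $\|\Pi v\|_{H^{k+1}}\lesssim\cS+Y_{-1}$.
\end{lemma}

\begin{proof}
Away from $\sfp=0$ this is elliptic regularity together with \eqref{crude}. By complex conjugation it remains to treat $\Gamma_c$. For $s\in\{1,\frac32,\dots,k+\frac12\}$ let
\[
b=\vartheta(t)\,\chi(\vr)\,\psi(E/\xi)\,\xi^s,
\]
cut off to a small conic neighborhood of the future null cone. The factors are nonnegative and are chosen as follows. The function $\vartheta$ decreases from $1$ to $0$ in $(T-1,T-\frac12)$. The function $\chi$ increases from $0$ to $1$ in $(\vr_e,\min(\vr',\vr_+))$. The function $\psi$ decreases from $1$ to $0$ in $(c,c_0)$.

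On the future null cone we have $H_\sfp t>0$, and $H_\sfp\vr<0$ where $\chi'\ne0$. By \eqref{lyap} we also have $H_\sfp(E/\xi)>0$ where $\psi'\neq0$. These strict inequalities persist in a conic neighborhood. Using \eqref{lyap} again for the factor $\xi^s$, we get
\begin{equation}\label{symb}
-bH_\sfp b\ge c'|\zeta|b^2-e^2,
\end{equation}
where $c'>0$ and $e$ has order $s+\frac12$ and is supported in $\sfp\ne0$.

Quantize $b$ as $\sB=\sum_{|\alpha|=k}\sB_\alpha\pa^\alpha$, where $\sB_\alpha$ has order at most $\frac12$. Then
\[
P\sB v=[P_0,\sB]v+\sum\sB_\alpha F_\alpha+\sum[P_h,\sB_\alpha]\pa^\alpha v .
\]
On the unit slab at time $t$, the operator $[P_h,\sB_\alpha]:H^1\to H^{-1/2}$ has norm $O(\ep t^{-3/4})$. Since $P$ is symmetric, $\operatorname{Im}\la P\sB v,\sB v\ra=0$. Therefore
\[
|\operatorname{Im}\la[P_0,\sB]v,\sB v\ra|\lesssim\cS\,\|\sB v\|_{H^{1/2}} .
\]
We now apply \eqref{symb} and the microlocal sharp G\aa rding inequality \cite[Appendix E]{DZ}, and bound the contribution of $e$ by elliptic regularity. This gives
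\[
\|\sB v\|_{H^{1/2}}\lesssim\cS+Y_{-1}+\|\sB'v\|_{H^s},
\]
where $\sB'$ has order zero and essential support slightly larger than that of $\sB$. For $s=1$ the last term is $O(Y_{-1})$. Induction on $s$, with nested cutoffs, proves the lemma.
\end{proof}

For a covector $n$ put $Q_n[z]=\fg(n,dz)\pa_tz-\frac12n_0\,\fg(dz,dz)$. For any weight $f$,
\begin{equation}\label{Tid}
Q_{df}[z]+f\bigl(Pz\,\pa_tz-\tfrac12\pa_th(dz,dz)\bigr)=\pa_\alpha\bigl(fQ_{dx^\alpha}[z]\bigr).
\end{equation}

\begin{lemma}\label{coer}
Let $j\le k$. Let $\beta$ have bounded derivatives and be supported in $\{t\le T-1,\ \vr\ge\vr'\}$, where $\vr'>\vr_e$. Let $n=-dt$, or let $n=d\vr$ and suppose that $\beta$ is supported in $\vr\le\vr''<\vr_+$. Then, for some $C$,
\[
\|\beta\,\pa\pa^jv\|_{L^2}^2\le C\int\beta^2Q_n[\pa_t^jv]+C\|\pa\pa^{\le j-1}v\|_{L^2(\operatorname{supp}\beta)}^2+C(Y_{-1}^2+\cS^2).
\]
\end{lemma}

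\begin{proof}
The contribution of $h$ can be absorbed, so we use $\fg_K$ in $Q_n$. We split $\beta^2$ by a quadratic partition of unity. For large $r$ we have $Q_n[z]\approx|\pa z|^2$, and $P_0$ is elliptic in the space variables. There the claim follows from elliptic regularity and \eqref{crude}.

For bounded $r$, note that $n$ is future timelike. So the symbol $Q_n(\zeta)$ is a positive multiple of $E$ on the future null cone. Take $\Pi$ elliptic on $\pm\Gamma_{c_0/2}$, with real symbol $\pi$ and with essential support meeting $\{\sfp=0\}$ only in $\pm\Gamma_{3c_0/4}$. For large $C$,
\[
\tau^{2j}Q_n(\zeta)+C\pi^2|\zeta|^{2j+2}+C\sfp^2|\zeta|^{2j-2}\gtrsim|\zeta|^{2j+2}.
\]
Apply G\aa rding's inequality to $\beta v$. We bound $\|\Pi\beta v\|_{H^{j+1}}$ by Lemma~\ref{low} and $\|\beta P_0v\|_{H^{j-1}}$ by \eqref{crude}. The remainder and the commutators with $\beta$ involve at most $j$ derivatives of $v$, on the support of $\beta$.
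\end{proof}

\begin{proof}[Proof of Theorem~\ref{LE}]
\emph{Step 1: the top order estimate.} Choose $R_{-1}$ large, $R_j=4R_{j-1}$ and $R\ge R_k$. Choose also $\vr_+>\vr_{-1}>\vr_0>\dots>\vr_k>\vr_e$. For $0\le j\le k$ put
\[
Y_j=\sup_t\|\pa\pa^{\le j}v(t)\|_{L^2}+\|v\|_{H^{j+1}(\vr\le\vr_j)}+\bigl\|r^{-\frac12-\eta}(\pa\pa^{\le j}v,r^{-1}v)\bigr\|_{L^2(r\ge R_j)} .
\]
We claim that $Y_j\lesssim Y_{j-1}+Y_{-1}+\cS$, and hence that
\begin{equation}\label{step1}
Y_k\lesssim Y_{-1}+\cS .
\end{equation}

Let $z=\pa_t^jv$. Integrate \eqref{Tid} with $f=\vartheta(t)\chi(\vr)$. Here $\vartheta$ decreases from $1$ to $0$ on an arbitrary unit interval in $t\le T-1$, and $\chi$ increases from $0$ to $1$ in $(\vr_j,\vr_{j-1})$. We choose $\vartheta,\chi,-\vartheta',\chi'$ to be squares of smooth functions. The terms containing $F^1_j$ and $\pa_th$ are $O(\cS^2)$. So is the term containing $F^2$, after up to $m+1$ integrations by parts in $t$. Thus
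\[
\int(-\vartheta')\chi\,Q_{-dt}[z]+\int\vartheta\chi'\,Q_{d\vr}[z]\lesssim\cS^2 .
\]
Apply Lemma~\ref{coer} to both integrals, and then the standard energy inequality. This bounds the first two terms of $Y_j$.

For the third term, let $\chi$ increase from $0$ to $1$ in $(R_{j-1},2R_{j-1})$, and put $f_0=1-r^{-2\eta}$. We use the multiplier $\chi f_0\pa_rz+qz$, where $q=\chi f_0/r+\frac12\chi'f_0$. For $\Box$ the bulk term is
\[
\chi'f_0z_r^2+\tfrac12\chi f_0'(z_t^2+z_r^2)+\chi\bigl(f_0/r-\tfrac12f_0'\bigr)|\ang z|^2-\tfrac12(\Delta_xq)z^2 .
\]
Up to $O(z^2)$ on the support of $\chi'$, this controls $\chi'z_r^2+\chi r^{-1-2\eta}(|\pa z|^2+r^{-2}z^2)$. The error $O(z^2)$ is bounded by $Y_{j-1}^2$.

For $P$, the only term that is quadratic in $\pa z$ and contains $\chi'$ is
\[
\chi'f_0\,\fg(dr,dz)z_r\ge\tfrac12\chi'f_0z_r^2-C\ep^2t^{-3/2}|\pa z|^2,
\]
because $\fg_K(dr,\cdot)=A\pa_r$. The other errors from $\fg_K-\mathfrak m$ gain a factor $r^{-1+3\eta}$ and are absorbed. Those from $h$ are absorbed, or bounded by $\cS^2$, using \eqref{hyp} and the definition of $\mathcal I_j$. The term with $F^2$ is handled by Cauchy--Schwarz, and the boundary term by the energy already estimated. Finally, elliptic regularity and \eqref{crude} recover the spatial derivatives in $r\ge R_j$. This proves the claim.

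\emph{Step 2: the trapped region.} Let $\mathcal A=\{t_0<t<T,\ 3R<r<4R\}$. Apply \eqref{price1} to $\chi\pa_t^iv$, where $\chi=1$ for $r\le3R$ and $\chi=0$ for $r\ge4R$. By \eqref{crude},
\begin{equation}\label{step2}
\|\pa_t^iv\|_{H^1(r\le3R)}\lesssim\cS+\|v\|_{H^{i+m+1}(\mathcal A)},\qquad i\le k-m-1 .
\end{equation}
Lemma~\ref{coer}, with $n=-dt$ and shrinking spatial cutoffs, recovers the spatial derivatives. The regions near $\vr=\vr_e$ and near $t=T$ are covered by $Y_k$. With \eqref{step1} we obtain $X\lesssim Y_{-1}+\cS$.

Next take $i=0$ in \eqref{step2}. Interpolate $H^{m+1}(\mathcal A)$ between $H^{k+1}(\mathcal A)$ and $H^{-m}(\mathcal A)$; the constants are uniform in $T$, by summation over unit slabs. Absorbing a small multiple of $X$, we get
\begin{equation}\label{step2b}
X\lesssim\cS+\|v\|_{H^{-m}(\mathcal A)} .
\end{equation}

\emph{Step 3: the lower order term.} Let $R_*\gg R$. In this step only constants denoted $C_*$ depend on $R_*$. We first prove the radiation condition
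\begin{equation}\label{somm}
\int_{4R\le r\le2R_*}r^{-1/2}\bigl(|L(rv)|^2+v^2\bigr)\,dr\,d\omega\,dt\le CX^2+C_*\cS^2 .
\end{equation}
Let $f(r)$ be a concave, nondecreasing symbol, equal to $r^{1/2}$ for $r\le2R_*$ and constant for $r\ge4R_*$. Multiply $Pv$ by $fr^{-1}L(rv)$, cut off to $r\ge2R$. The cutoff errors are $O(X^2)$. For $\Box$ the boundary term is nonnegative, and the bulk term with respect to $dr\,d\omega\,dt$ is
\[
\tfrac12f'|L(rv)|^2-\tfrac12(fr^{-2})'|\nabla_\omega(rv)|^2\ge\tfrac12f'|L(rv)|^2 .
\]
With $e=\fg-\mathfrak m$, the remaining bulk and boundary integrands are bounded, respectively, by
\[
f\bigl|(Le)(dv,dv)\bigr|+fr^{-1}|e|\bigl(|\pa v|^2+r^{-2}v^2\bigr),\qquad f|e|\bigl(|\pa v|^2+r^{-2}v^2\bigr).
\]
Since $f\le r^{1/2}$, the part $\fg_K-\mathfrak m$ contributes $CX^2$. Since $f\lesssim R_*^{1/2}$, the tensor $h$ and the source contribute $C_*\cS^2$. This bounds $L(rv)$. To bound $v$, integrate
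\[
L\bigl(r^{-3/2}(rv)^2\bigr)=-\tfrac32r^{-1/2}v^2+2r^{-1/2}vL(rv)
\]
over $r\le2R_*$, with the same cutoff. The boundary terms at $t=T$ and $r=2R_*$ have the good sign, and \eqref{somm} follows.

Now let $F\in C_c^\infty(\mathcal A)$ with $\|F\|_{H^m}=1$. Let $\psi$ be the backward solution of $P_0\psi=F$ in $\vr>\vr_+$. Reversing the Boyer--Lindquist time and angle is an isometry. So $\|\psi\|_{L^2(r\le2R_*)}\le C_*$ by \eqref{price1}, and \eqref{price2} holds with $\uL$ in place of $L$. By finite speed of propagation, $\psi$ vanishes near $t=T$, and near the future horizon in $t\ge t_0$.

Let $\chi_*=1$ for $r\le R_*$ and $\chi_*=0$ for $r\ge2R_*$, with $|\chi_*'|\lesssim R_*^{-1}$. Then
\[
\int vF=\int\chi_*\psi P_0v+\int A\chi_*'\bigl(r\psi\,\pa_r(rv)-rv\,\pa_r(r\psi)\bigr)\,dr\,d\omega\,dt .
\]
The last bracket equals
\[
r\psi\,L(rv)+rv\,\uL(r\psi)-\pa_t(r^2v\psi),
\]
and the time derivative integrates to zero. By \eqref{price2} and \eqref{somm},
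\[
\|v\|_{H^{-m}(\mathcal A)}\le CR_*^{-1/4}X+C_*\cS .
\]
For $R_*$ large, \eqref{step2b} now gives $X\lesssim\cS$. The theorem follows for small $\ep$.
\end{proof}

\section{Sharp decay near the light cone}\label{s:cone}

We return to the solution $u$ and assume \eqref{B1} and \eqref{B2}. Put $U=ru$ and $\cW=\{2\le p\le2t^\gamma\}$. Let $\chi=\chi(p/t^\gamma)$ equal $1$ for $p\le t^\gamma$ and $0$ for $p\ge2t^\gamma$. Define an approximate eikonal function $\sigma$ by
\[
\cL\sigma=0,\qquad\sigma|_{t=t_0}=p,\qquad\text{where}\quad\cL=tL+\tfrac12\chi GU\pa_r .
\]
Put $J=-\pa_r\sigma>0$ and $\pa_\sigma=-J^{-1}\pa_r$. With $\beta=\frac12\pa_r(\chi GU)$ we have
\[
\cL\log t=1,\qquad\cL\log J=-\beta,\qquad[\cL,\pa_\sigma]=0 .
\]
Outside $\cW$ we have $\sigma=p$, and $\sigma\ge2$ on the support of $u$.

\begin{theorem}\label{cone}
In the region $r\ge t/2$, $p\ge2$,
\begin{gather}
|\pa u|\lesssim\ep t^{-1},\qquad|\pa^2u|\lesssim\ep t^{-1}J\sigma^{-5/4},\label{sharp}\\
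t^{-C\ep}\lesssim J,\ p/\sigma\lesssim t^{C\ep},\qquad|\pa_\sigma\log J|\lesssim\ep\sigma^{-5/4}\log t,\qquad|\Omega\sigma|\lesssim t^{2\delta},\label{eik}\\
|u_{\le n}|+p|\pa u_{\le n}|+p^2|\pa^2u_{\le n}|\lesssim\ep t^{-1+C\ep}p^{\delta_0},\qquad n\le N/2+1.\label{lowcone}
\end{gather}
\end{theorem}

\begin{proof}
We have $\cL p=O(\ep t^\delta)$, so $|p-\sigma|\lesssim\ep t^\delta$. Each integral curve of $\cL$ crosses the strip $t^\gamma\le p\le2t^\gamma$ at most once, during a bounded interval of $\log t$. It does so when $t\approx\sigma^{1/\gamma}$, and afterwards remains in $\cW_0=\{2\le p\le t^\gamma\}$. In the strip, \eqref{B3} and \eqref{A2} give $|\beta|\lesssim\ep t^{\delta-\gamma}$ and $|\pa_r\beta|\lesssim\ep t^{\delta-2\gamma}$. Hence $J\approx1$ and $\sigma\approx p$ outside $\cW_0$, where all the claims follow from \eqref{B3} and the transport equations.

Let $\mu=\delta/\gamma$ and $N_2=N_1-3w$. When a curve enters $\cW_0$, or starts there at time $t_0$, we have
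\begin{equation}\label{entry}
|\pa_rU_{\le N_2}|\lesssim\ep\sigma^{-1+\mu},\qquad|\pa_r^2U|\lesssim\ep\sigma^{-2+\mu}.
\end{equation}

In $\cW$ we have $L=t^{-1}(S+p\pa_r)$, so $\pa_\alpha=\ho_\alpha\pa_r+O(t^{-1+\gamma})Z$. Also
\[
r\Box u=2L\pa_rU-L^2U+r^{-1}\Delta_\omega u .
\]
Multiply \eqref{div} by $rt/2$ and use \eqref{normal}, \eqref{B1} and \eqref{A2}. In $\cW_0$ we obtain
\begin{equation}\label{asymp}
\cL U_r=-\tfrac12(G-G_B)U_r^2+\mathsf R,\qquad|\mathsf R_{\le N_2}|\lesssim\ep t^{-\delta_0/2}.
\end{equation}
Indeed, $\mathsf R$ consists of $-\frac12(\pa_rG)UU_r$ and of terms that are $O(\ep t^{-1+3\gamma})$ together with their derivatives. Since $\sigma\lesssim t^\gamma$, we have $t^{-\delta_0/3}\lesssim\sigma^{-2}t^{-\gamma}$.

By \eqref{dini} the coefficient in the Riccati equation \eqref{asymp} is integrable in $\log t$. Hence $|U_r|\lesssim\ep\sigma^{-1+\mu}$. It follows that $|\beta|\lesssim\ep$, which bounds $J$. Since $p=2+\int_2^\sigma J^{-1}d\sigma$, it also bounds $p/\sigma$. Next,
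\[
\cL\pa_\sigma U_r=-(G-G_B)U_r\,\pa_\sigma U_r+O(\ep t^{-\delta_0/3}),
\]
so $|\pa_\sigma U_r|\lesssim\ep\sigma^{-3/2}$ by \eqref{dini} and \eqref{entry}. Therefore $|\pa_\sigma\beta|\lesssim\ep\sigma^{-3/2}$. We integrate
\[
\cL\pa_\sigma\log J=-\pa_\sigma\beta,\qquad\cL\Omega\sigma=\tfrac12J\,\Omega(\chi GU)
\]
to complete the proof of \eqref{sharp} and \eqref{eik}.

For \eqref{lowcone} we may replace $\pa$ by $\pa_r$ in the definition of $U_I$, since the difference is $O(\ep t^{-1+2\gamma})$. The fields $\pa_r,\Omega,S$ commute with $tL$, and $[S,\pa_r]=-\pa_r$. For $|I|=n\le N_2$, \eqref{asymp} therefore gives
\[
|\cL\pa_rU_I|\lesssim\ep|\pa_rU_{\le n}|+|U_{rr}||U_{\le n}|+\bigl(|U_{<n}|+|\pa_rU_{<n}|\bigr)|\pa_rU_{<n}|+\ep t^{-\delta_0/2}.
\]
Here we used that $\Omega$ and $S$ count as at least two derivatives. Let $\mu_n=2^n\mu$, so that $\mu_n\le\delta_0$, and put
\[
M_n(t)=\sup_{\cW_0}\sigma^{1-\mu_n}|\pa_\sigma U_{\le n}(t)| .
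\]
Integrating from $\sigma=2$ gives $|U_{\le n}|\lesssim\sigma^{\mu_n}M_n$. We know that $M_0\lesssim\ep t^{C\ep}$. If the same holds for $M_{n-1}$, then $|U_{rr}|\lesssim\ep J\sigma^{-3/2}$ yields
\[
\sigma^{1-\mu_n}|\cL\pa_\sigma U_I|\lesssim\ep M_n+\ep^2t^{C\ep}+\ep t^{-\gamma}.
\]
By \eqref{entry} and Gronwall's inequality, $M_n\lesssim\ep t^{C\ep}$ with a larger $C$. This bounds the first two terms of \eqref{lowcone} up to order $N_2$.

For the third term, \eqref{KS}, \eqref{leib} and \eqref{box} give
\[
p|\pa^2u_{\le n}|\lesssim|\pa u_{\le n+w}|+\ep t^{C\ep}\bigl(p^{\delta_0}|\pa^2u_{\le n}|+|\pa u_{\le n}|\bigr).
\]
We conclude by absorption, using the elementary bound
\begin{equation}\label{young}
t^{C\ep}p^{\delta_0}\le p+(t/p)^{2C\ep}.\qedhere
\end{equation}
\end{proof}

\begin{lemma}
For $n\le N-w$,
\begin{equation}\label{KS2}
\ell|\pa^2u_{\le n}|\lesssim|\pa u_{\le n+w}|+(t/p)^{C\ep}\bigl(|\pa u_{\le n+1}|+\ell^{-1}|u_{\le n}|\bigr).
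\end{equation}
\end{lemma}

\begin{proof}
Estimate the low factor in \eqref{leib} by \eqref{B3} for $r\le t/2$, and by \eqref{lowcone} for $r\ge t/2$. In the two cases, $r|\cN_{\le n}|$ is bounded by
\begin{gather*}
\ep\bigl(\ell|\pa^2u_{\le n}|+|\pa u_{\le n}|+r^{-1}|u_{\le n}|\bigr),\\
\ep t^{C\ep}\bigl(p^{\delta_0}|\pa^2u_{\le n}|+p^{-1/2}|\pa u_{\le n}|+p^{-3/2}|u_{\le n}|\bigr).
\end{gather*}
Now use \eqref{KS}, \eqref{box} and \eqref{young}.
\end{proof}

We next construct the weight. Let $\Phi$ be smooth and nondecreasing, with $\Phi(y)=0$ for $y\le2$ and $\Phi(y)=\log y$ for $y\ge4$. Put
\[
W=\exp\bigl(\ep\,\Phi(t/\sigma)(1+\sigma^{-1/4})\bigr).
\]
Then $W=1$ for $r\le t/2$, and by \eqref{eik}
\begin{equation}\label{Wsize}
(t/p)^{\ep/2}\lesssim W\lesssim(t/p)^{3\ep}.
\end{equation}

\begin{lemma}\label{weight}
Fix $K$ sufficiently large, and then take $\ep$ small. If $z$ vanishes for $p\le2$, then at each time
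\begin{equation}\label{poinc}
\int_{r\ge t/2}W^K\bigl(J\sigma^{-5/4}z\bigr)^2dx\lesssim\int_{r\ge t/2}W^K|\pa_rz|^2dx,
\end{equation}
and, for some $c>0$,
\begin{multline}\label{ghost}
\frac{d}{dt}\int(W^K-1)Q_{-dt}[z]\,dx+c\ep t^{-2\gamma}\int_{\cW}W^K|\bpa z|^2dx\\
\le\frac{C\ep}{t}\int W^K|\pa z|^2dx+C\int(W^K-1)\bigl(|Pz||\pa z|+|\pa_th(dz,dz)|\bigr)dx .
\end{multline}
\end{lemma}

\begin{proof}
As a function of $t$ and $\sigma$, the weight satisfies
\[
|\pa_t\log W|\lesssim\ep/t,\qquad\tfrac\ep4\Phi(t/\sigma)\sigma^{-5/4}\le-\pa_\sigma\log W\lesssim\ep\sigma^{-1}\log t .
\]
In $\cW$ we have $\Phi(t/\sigma)\gtrsim\log t$, and outside $\cW$ we have $J=1$. By \eqref{eik}, $W^KJ$ is therefore nonincreasing in $\sigma$ for large $K$. Hence
\[
W^KJz^2\le\sigma\int_2^\sigma W^KJ|\pa_\sigma z|^2d\sigma .
\]
Integrate against $\sigma^{-5/2}d\sigma\,d\omega$. Since $d\sigma=J|dr|$ and $r\approx t$, this gives \eqref{poinc}.

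For \eqref{ghost} we use \eqref{Tid} with $f=W^K-1$. We have
\[
df=O(\ep W^K/t)\,dt+\lambda n,\qquad\lambda=-J\pa_\sigma W^K\ge0,\qquad n=-J^{-1}d\sigma .
\]
By the equation for $\sigma$, $n$ is the sum of $dr-(1+\chi GU/2t)dt$ and an angular covector of size $O(t^{-1+3\delta})$. Therefore
\[
\fg(n,n)=-\chi GU/t+Gu+O(t^{-3/2}).
\]
This is $O(t^{-3/2})$ in $\cW_0$ and $O(t^{-1+\delta})$ elsewhere. In both cases $\lambda|\fg(n,n)|\lesssim\ep W^K/t$. So, at an acceptable cost, we may add a multiple of $dt$ to $n$ to make it $\fg$-null.

The form $Q_n[z]$ is then nonnegative, and comparable to the squared distance from $dz$ to the line $\mathbb Rn$. Since $n=\ho+O(t^{-1+3\delta})$, it controls $|\bpa z|^2$ up to $O(t^{-1}|\pa z|^2)$. Finally, $\lambda\gtrsim\ep t^{-2\gamma}W^K$ in $\cW$.
\end{proof}

\section{Commuting with derivatives and vector fields}\label{s:comm}

\begin{theorem}\label{energy}
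Assume \eqref{B1} and \eqref{B2}. Then for $t\le T$ and $n=N-m-1$,
\[
\|\pa u_{\le N}(t)\|_{L^2}+\bigl\|r^{-\frac12-\eta}(\pa u_{\le n},\,r^{-1}u_{\le n})\bigr\|_{L^2([t_0,t]\times\{\vr\ge\vr_e\})}\lesssim\ep_0t^{C\ep}.
\]
\end{theorem}

\begin{proof}
For $r\le t/2$ we have $|\pa h|\lesssim\ep t^{-1/2+\delta}r^{-1}$. Since $\pa_t=t^{-1}(S-r\pa_r)$, we also have $|\pa_th|\lesssim\ep t^{-3/2+\delta}$ there. So \eqref{hyp} holds with $C\ep$ in place of $\ep$.

Let $I=(\alpha,j,l)$ with $|I|=n\le N$, and put $v=\Omega^jS^lu$. By \eqref{comm},
\begin{equation}\label{commuted}
\pa^\alpha P_0v+P_hu_I=\cN^I+\pa^\alpha\cR_v,\qquad\cN^I=\pa^\alpha\Omega^j(S+2-rA'/A)^l\cN+P_hu_I .
\end{equation}
The term in which all vector fields fall on the last factor of $P_hu$ cancels in $\cN^I$. Consider any other term $h_{I_1}\pa^2u_{I_2}$. Either $I_1$ contains a derivative $\pa$, or $I_2$ has lost one of the fields $\Omega,S$. Hence
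\begin{equation}\label{NI}
|\cN^I|\lesssim\sum_{\substack{n_1+n_2\le n\\ n_2\le n-w}}|u_{\le n_1}||\pa^2u_{\le n_2}|+\sum_{n_1+n_2\le n}\bigl(|\pa u_{\le n_1}|+\Lambda|u_{\le n_1}|\bigr)|\pa u_{\le n_2}| .
\end{equation}

\emph{The region $r\le R$.} Here $|\cN^I|\lesssim\ep t^{-1+\delta}(|\pa u_{\le N}|+|u_{\le N}|)$. When $\pa^\alpha$ consists of time derivatives, we have the better bound
\begin{equation}\label{Ncpt}
|\cN^I|\lesssim\ep t^{-1-\delta_0/2}\bigl(|\pa u_{\le N}|+|u_{\le N}|\bigr)+\ep t^{-1+\delta}|u_{\le N-w+2}| .
\end{equation}
Indeed, \eqref{B2} applies if a low factor of $u$ carries a derivative $\pa$. Otherwise the term has the form $\pa^{\le1}h_{I_1}\pa^{\le2}u_{I_2}$ with $I_1$ low. Then either $|I_2|\le N-w$, or $I_1$ contains $\pa_t$. In the latter case $\pa_t=t^{-1}(S-r\pa_r)$ gains a factor $t^{-1}$ on the coefficient $H$.

\emph{The region $R\le r\le t/2$.} By \eqref{B3} and \eqref{KS2},
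\begin{equation}\label{Nint}
|\cN^I|\lesssim\ep r^{-5/4}\bigl(|\pa u_{\le N}|+r^{-1}|u_{\le N}|\bigr).
\end{equation}

\emph{The region $r\ge t/2$.} We claim that, for some $C_1$,
\begin{multline}\label{Ncone}
\frac t\ep|\cN^I|\lesssim|\pa u_{\le n}|+t^\delta1_\cW|\bpa u_{\le n}|+J\sigma^{-5/4}|u_{\le n}|\\
+(t/p)^{C_1\ep}\bigl(|\pa u_{<n}|+p^{-1}|u_{<n}|\bigr).
\end{multline}
In the first sum of \eqref{NI}, the terms with $n_1$ low are handled by \eqref{lowcone}, \eqref{young} and \eqref{KS2}. All other terms with $n_1,n_2<n$ are handled by \eqref{lowcone}. The terms $|u_{\le n}||\pa^2u|$ and $|\pa u||\pa u_{\le n}|$ are handled by \eqref{sharp}.

There remain $\Lambda|u||\pa u_{\le n}|$ and $\Lambda|u_{\le n}||\pa u|$. Outside $\cW$ they are acceptable by \eqref{B1}. In $\cW$ we use their exact form. Up to acceptable cubic terms, and with $H$ evaluated at $u=0$, they are
\[
u\,\pa_\mu H^{\alpha\beta}\pa_\alpha\pa_\beta u_{I'}\quad(|I'|=n-1)\qquad\text{and}\qquad\pa_\alpha H^{\alpha\beta}u_I\,\pa_\beta u .
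\]
Write $\pa_\alpha=\ho_\alpha\pa_r+O(\bpa)$ and use \eqref{A2}. The first is then bounded by
\[
\ep t^{-1}|\pa u_{\le n}|+\ep t^{-1+\delta}|\bpa u_{\le n}| .
\]
The second is bounded by $\ep t^{-1-\delta_0/2}|u_I|$, which suffices because $J\sigma^{-5/4}\gtrsim t^{-2\gamma}$. This proves \eqref{Ncone}. The same decomposition gives
\begin{equation}\label{dh}
|\pa_\mu h(dz,dz)|\lesssim\ep t^{-1}\bigl(|\pa z|+t^\delta1_\cW|\bpa z|\bigr)|\pa z| .
\end{equation}

\emph{The weighted energies.} Take $K_N$ as in Lemma~\ref{weight}, and put $K_{n-1}=6K_n+4C_1$. Define
\[
\mathcal E(t)=\sum_{n\le N}\int W^{K_n}|\pa u_{\le n}|^2dx,\qquad
\mathcal G(t)=\sum_{n\le N}\int_{t_0}^t\!\int_\cW\ep s^{-2\gamma}W^{K_n}|\bpa u_{\le n}|^2dx\,ds .
\]
By \eqref{Wsize} and \eqref{hardy},
\[
\int_{r\ge t/2}W^{K_n}(t/p)^{2C_1\ep}\bigl(|\pa u_{<n}|^2+p^{-2}|u_{<n}|^2\bigr)dx\lesssim\int W^{K_{n-1}}|\pa u_{<n}|^2dx\le\mathcal E .
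\]
Combine this with \eqref{poinc}, \eqref{Ncone}, \eqref{dh} and Cauchy--Schwarz. For any $\varsigma>0$, the spacetime integrals over $r\ge t/2$ of
\[
W^{K_n}|\cN^I|\bigl(|\pa u_I|+r^{-1}|u_I|\bigr),\qquad W^{K_n}|\pa_\mu h(du_I,du_I)|,\qquad|\cN^I|^2
\]
are then bounded by
\[
\mathcal Q(t)=\varsigma\,\mathcal G(t)+C_\varsigma\int_{t_0}^t\ep\,\mathcal E(s)\frac{ds}s .
\]
Moreover $Pu_I=\cN^I+O(r^{-2+\eta}|\pa u_{\le n}|)$ and $W^K-1\lesssim\ep W^K\log t$. So \eqref{ghost} gives
\begin{equation}\label{E1}
\sum_n\int(W^{K_n}-1)|\pa u_{\le n}(t)|^2dx+\mathcal G(t)\lesssim\ep_0^2+\mathcal Q(t).
\end{equation}

\emph{The unweighted energies.} For $v=\Omega^jS^lu$ with $w(|j|+l)\le N$, put $k=N-w(|j|+l)$. Then $k\ge w-1$, by the choice of $N$. Let $X_v$ be the $X_k$ norm of $v$ on $[t_0,t]$, and let $\mathcal X$ be the sum of these norms.

Apply Theorem~\ref{LE} to $v$, cut off to vanish near $t_0$; the cutoff costs $O(\ep_0)$. We take $F^2$ to be the part of $\cR_v$ in $r\le2R$, using a cutoff equal to $1$ for $r\le R$. Since $w\ge2m+3$, \eqref{comm} shows that $\|F^2\|_{H^{k+m+1}}$ and $\|\pa^\alpha\cR_v\|_{L^2}$ are bounded by the norms $X_{v'}$ of the functions preceding $v$. The rest of $\cR_v$ contributes at most $C\sum X_{v'}X_v$ to $\mathcal I_j$.

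The nonlinear terms in $r\le t/2$ contribute $O(\ep\mathcal X^2)$. For $r\ge R$ this follows from \eqref{Nint}. For $r\le R$ the $L^2$ norms are immediate, and \eqref{Ncpt} bounds the $L^1_tL^2_x$ norm by $C\ep\mathcal X$, since $u_{\le N-w+2}$ is controlled in spacetime $L^2$. Thus
\[
X_v^2\lesssim\ep_0^2+\sum_{v'\text{ preceding }v}X_{v'}^2+\ep\mathcal X^2+\mathcal Q(t).
\]
Induction along the ordering gives $\mathcal X^2\lesssim\ep_0^2+\mathcal Q$ for small $\ep$. Add \eqref{E1} and take $\varsigma$ small to obtain
\[
\mathcal E(t)+\mathcal X(t)^2\lesssim\ep_0^2+\int_{t_0}^t\ep\,\mathcal E(s)\frac{ds}s .
\]
Gronwall's inequality completes the proof.
\end{proof}

\section{Pointwise decay}\label{s:ptw}

\begin{theorem}\label{decay}
Assume \eqref{B1} and \eqref{B2}. Then both hold with $C\ep_0$ in place of $\ep$.
\end{theorem}

We take $\ep$ so small that all exponents $C\ep$ are much less than $\eta$. For $t\le2t_0$ the theorem follows from Sobolev embedding, so let $t\ge2t_0$. We first show that
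\begin{equation}\label{first}
|u_{\le n}|+\ell|\pa u_{\le n}|+\ell^2|\pa^2u_{\le n}|\lesssim\ep_0t^{-1+3\eta}p^{1/2},\qquad n\le N-10w .
\end{equation}
For $4R\le r\le t/2$, Sobolev embedding in the variables $\log t$, $\log(r/t)$ and $\omega$ gives, as in \cite{MTT,LT1},
\[
|z(t,x)|^2\lesssim t^{-1}r^{-3}\int_{t/2}^t\int_{r/4\le|x'|\le r}|S^{\le1}\Omega^{\le2}(r\pa_r)^{\le1}z|^2dx'\,dt' .
\]
For $r\le4R$ we use ordinary Sobolev embedding and $t\pa_t=S-r\pa_r$. For $r\ge t/2$ we work at fixed time, and use
\[
|z|\lesssim t^{-1}p^{1/2}\|\pa\Omega^{\le2}z\|_{L^2},\qquad|\pa z|\lesssim t^{-1}p^{-1/2}\|(p\pa)^{\le1}\Omega^{\le2}\pa z\|_{L^2(r\ge t/2)} .
\]
Together with Theorem~\ref{energy}, \eqref{KS2} and \eqref{hardy}, these inequalities prove \eqref{first}.

Now insert \eqref{first} in \eqref{leib}, estimating the low factor by \eqref{B3} or \eqref{lowcone}. For $n\le N-10w$ we get
\begin{equation}\label{Nbd}
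|\cN_{\le n}|\lesssim\ep_0r^{-2}t^{-1-\delta_0+2\delta}\quad(r\le t/2),\qquad|\cN_{\le n}|\lesssim\ep_0t^{-2+4\eta}p^{-1}\quad(r\ge t/2).
\end{equation}

To improve the gradient bound we use the stationary operator. Let $Y=\pa_\vr$ in the coordinates $(t,\vr,\theta,\varphi)$. By \eqref{kerr},
\begin{equation}\label{stat}
\begin{gathered}
\Sigma\Box_{g_K}=L_0+S(r^2)\pa_t^2+S(1)\pa_t\pa^{\le1},\\
L_0=Y\Delta Y+2a\pa_\varphi Y+\Delta_\omega .
\end{gathered}
\end{equation}
For $r_1\ge10R$ and functions of $x$, put
\[
\|f\|_*=\sup_\rho\rho^{-3/2}\|f\|_{L^2(\rho\le r\le2\rho,\ r\le r_1)} .
\]

\begin{lemma}\label{statlem}
Let $\mathbf b$ be the supremum of $|\nabla\nabla^{\le k}v|+r|\nabla^2\nabla^{\le k}v|$ over $r_1/4\le r\le r_1$. Then
\[
\|\nabla\nabla^{\le k}v\|_*+\|r\nabla^2\nabla^{\le k}v\|_*\lesssim\log r_1\,\bigl(\|\nabla^{\le k+2}L_0v\|_*+\mathbf b\bigr).
\]
\end{lemma}

\begin{proof}
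Let $f=L_0v$, and let $\|\cdot\|$ denote the norm in $L^2(\mathbb S^2)$. For $i\ge1$ the function $z=Y^iv$ satisfies
\[
\Delta Y^2z+(i+1)\Delta'Yz+2a\pa_\varphi Yz+\bigl(\Delta_\omega+i(i+1)\bigr)z=Y^if .
\]
Multiply by $Yz$ and integrate over $\vr_e\le\vr\le\vr'$, where $\vr'>\vr_+$. The term containing $a$ drops out. Since $\Delta(\vr_e)<0$ and $\Delta'\approx\vr$, we get
\begin{multline}\label{rellich}
\int_{\vr_e}^{\vr'}\Delta'\|Yz\|^2d\vr+\Bigl(|\Delta|\|Yz\|^2+\|\nabla_\omega z\|^2-i(i+1)\|z\|^2\Bigr)(\vr_e)\\
\le C\int_{\vr_e}^{\vr'}\vr^{-1}\|Y^if\|^2d\vr+\|\nabla_\omega z(\vr')\|^2 .
\end{multline}

We first bound $\|\nabla v\|_*$. The spherical mean of $v$ satisfies $\Delta Y\bar v=\int_{\vr_+}^\vr\bar f\,d\vr$, which suffices for that part. So suppose that $v$ has mean zero. Take $i=1$ and $\vr'=\vr(r_1)$. Since $\|\nabla_\omega z\|^2\ge2\|z\|^2$, the boundary term on the left is nonnegative. Hence
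\[
\int\vr\|Y^2v\|^2d\vr\lesssim\log r_1\,\|Yf\|_*^2+\mathbf b^2 .
\]
Integrating inward from $r_1$ bounds $\sup_\vr\|Yv\|$. The equation, read in $H^{-1}(\mathbb S^2)$, gives
\[
\|\nabla_\omega v\|\lesssim\|f\|+\vr^2\|Y^2v\|+\vr\|Yv\|,
\]
which bounds the angular part.

For $r\ge R/2$ the operator $r^{-2}L_0$ is uniformly elliptic and annihilates constants. Interior estimates on dyadic shells give the higher derivatives there.

For $r\le R$, apply \eqref{rellich} to $(1-\Delta_\omega)^{j/2}v$ with $i+j\le k+2$, averaging over $\vr'$ near $\vr(R)$. This is legitimate because $\Delta_\omega$ commutes with $L_0$. The case $i=1$ is as above. For $i\ge2$ the negative boundary term is controlled by the term $|\Delta|\|Yz\|^2$ of the case $i-1$. This bounds all derivatives containing $Y^2$. Integration in $\vr$ gives those containing a single $Y$, and the equation gives the purely angular ones.
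\end{proof}

\begin{proof}[Proof of Theorem~\ref{decay}]
Let $r\le t/2$. By \eqref{first} and $\pa_t=t^{-1}(S-r\pa_r)$, every $z=u_I$ with $|I|\le N-13w$ satisfies
\[
|\pa_tz|+t|\pa_t^2z|\lesssim\ep_0t^{-3/2+3\eta}.
\]
Fix $t$ and take $r_1=t^{1/2+\delta_0}$. Apply Lemma~\ref{statlem} to $v=\Omega^jS^lu$, for all $k$ with
\[
k+w|j|+(w+2)l\le\tfrac65(N_1+5w).
\]
All orders that occur are less than $N-15w$. By \eqref{first}, $\mathbf b\lesssim\ep_0t^{-1-\delta_0+3\eta}$. By \eqref{stat}, \eqref{comm} and \eqref{Nbd},
\[
\|\nabla^{\le k+2}L_0v\|_*\lesssim\ep_0t^{-1-\delta_0+2\delta}+t^\eta\sum\|\nabla\nabla^{\le k+3}v'\|_*+t^\eta\sum\|\nabla\nabla^{\le k+2}v''\|_* .
\]
The terms on the right precede $v$ and lie in the same range of indices. We may therefore induct along the ordering, losing at most $t^{2\eta}$ at each of at most $N^2$ steps. The left side of Lemma~\ref{statlem} is thus $O(\ep_0t^{-1-\delta_0+3\delta})$. Sobolev embedding on dyadic shells for $r\le r_1$, and \eqref{first} for $r\ge r_1$, give
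\begin{equation}\label{grad}
|\pa u_{\le N_1+3w}|\lesssim\ep_0t^{-1-\delta_0/2}\qquad(r\le t/2).
\end{equation}
This improves \eqref{B2}.

Now let $z=u_I$ with $|I|\le N_1+2w$. By \eqref{box}, \eqref{first}, \eqref{Nbd} and \eqref{grad},
\begin{equation}\label{flat}
|\Box z|\lesssim\ep_0t^{4\eta}\la r\ra^{-2}p^{-1}.
\end{equation}
Fix $x_0$ with $|x_0|=R$. Define $\tilde z=\chi z+(1-\chi)z(t,x_0)$ on all of $\mathbb R^3$, where $\chi=0$ for $r\le R$ and $\chi=1$ for $r\ge2R$. By \eqref{grad}, $\tilde z$ also satisfies \eqref{flat}, and $\tilde z-z=O(\ep_0/t)$. The flat fundamental solution is positive, so we may compare with a radial solution. This gives
\[
|\tilde z|\lesssim\frac{\ep_0}t+\frac{\ep_0t^{4\eta}}r\int_{t-r}^{t+r}\int_0^{s/2}\frac{dr'\,ds}{\la r'\ra\la s-2r'\ra}\lesssim\ep_0t^{-1+5\eta}.
\]

Finally let $|I|\le N_1$. Integrate $\uL L(rz)=r^{-1}\Delta_\omega z-r\Box z$ along the incoming ray through $(t,x)$, starting at $p=2$ or at $t=t_0$. By the last two estimates, $|L(rz)|\lesssim\ep_0t^{-1+6\eta}$. Since $p\,\pa_r=tL-S$, we get $p|\pa_r(rz)|\lesssim\ep_0t^{6\eta}$. Together with $|\ang z|\lesssim r^{-1}|\Omega z|$, these bounds give $\ell|\pa z|\lesssim\ep_0t^{-1+6\eta}$. This improves \eqref{B1}, and completes the proofs of Theorems~\ref{decay} and~\ref{main}.
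\end{proof}

\section{Blow-up when the Dini condition fails}\label{s:blow}

Let $\kappa(r)$ be a positive nonincreasing symbol of order zero. For small $u$ define $g$ by
\[
\sqrt{|g|}\,g^{\alpha\beta}=\sqrt{|g_K|}\bigl(g_K^{\alpha\beta}+2\kappa u\,\delta^\alpha_0\delta^\beta_0\bigr).
\]
This metric satisfies \eqref{A1} and \eqref{A2}, and $G=2\kappa+O(r^{-2})$. The equation $\Box_gu=0$ becomes
\begin{equation}\label{ex}
\Box_{g_K}u+\kappa(r)\,\pa_t^2(u^2)=0 .
\end{equation}

\begin{theorem}\label{blowup}
Let $|a|<M$. If $\int_1^\infty\kappa(r)\,dr/r<\infty$, then \eqref{ex} has a global solution for all small data as in Theorem~\ref{main}. If the integral diverges, then \eqref{ex} has no global smooth solution with $u_0=0$ and $0\le u_1\not\equiv0$, where $u_1$ is smooth and compactly supported in the region in which $t$ is the Boyer--Lindquist time.
\end{theorem}

\begin{proof}
The first statement is a case of Theorem~\ref{main}. For the second we use a positive exponential test function, as in \cite{Si,YZ}. In this proof $t$ is the Boyer--Lindquist time throughout $\vr>\vr_+$, and $\vr^*$ is the tortoise coordinate. Put
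\[
\varpi=-g_K^{tt}=\Sigma^{-1}\bigl((\vr^2+a^2)^2/\Delta-a^2\sin^2\theta\bigr)>0 .
\]

Let $\lambda>0$ be large. Let $\Theta(\theta)>0$ be the ground state of $-\Delta_\omega-\lambda^2a^2\sin^2\theta$, with eigenvalue $\nu\ge-\lambda^2a^2$. Consider the equation
\[
(\Delta y')'=\bigl(\lambda^2(\vr^2+a^2)^2/\Delta+\nu\bigr)y .
\]
The function $(\vr^2+a^2)^{1/2}y$ satisfies a Schr\"odinger equation in $\vr^*$, whose potential is $\lambda^2$ plus an integrable function. So there is a solution asymptotic to $e^{\lambda\vr^*}$ at the horizon, and it satisfies $|y|\lesssim\vr^{-1}e^{\lambda\vr^*}$. The coefficient of $y$ on the right is positive, so $y$ is positive and increasing. Thus $\psi=e^{-\lambda t}y\Theta$ is a positive axisymmetric solution of $\Box_{g_K}\psi=0$.

Suppose that $u$ is a global smooth solution. Since $g=g_K$ where $u=0$, local uniqueness shows that $u$ is supported in the $g_K$-causal future of its data. In particular, $u(t)$ has compact support in $\vr>\vr_+$, contained in $r\le t+C$. With $d\mu=\Sigma\,d\vr\,d\omega$ put
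\[
I=\int\varpi u\psi\,d\mu,\qquad Q=\int\kappa u^2\psi\,d\mu,\qquad K=I-Q .
\]
Multiply \eqref{ex} by $\psi$ and integrate. The terms containing $\pa_\phi$ drop out, leaving $I''+2\lambda I'=(\pa_t+\lambda)^2Q$. That is,
\[
K''+2\lambda K'=\lambda^2Q\ge0 .
\]
Since $K(0)=0<K'(0)$, we have $K'>0$ and $I\ge K>0$ for $t>0$.

For large $\lambda$ the function $\varpi^2\psi$ is integrable at the horizon. By Cauchy--Schwarz,
\[
I^2\le Q\int_{r\le t+C}\varpi^2\psi\,\kappa^{-1}d\mu\lesssim\frac Q{b(t)},\qquad b(t)=\frac{\kappa(t+C)}{t+C}.
\]
Hence $K''+2\lambda K'\ge cbK^2$ for some $c>0$. Here $b$ is nonincreasing and not integrable.

We claim that $K'>c_1bK^{3/2}$ for all $t\ge1$, if $c_1>0$ is small. This holds at $t=1$. At a first time of equality we would have
\[
K''\ge cbK^2-2\lambda c_1bK^{3/2}\ge\tfrac c2bK^2>\tfrac32c_1^2b^2K^2\ge(c_1bK^{3/2})',
\]
which is impossible. Integrating the claim gives $c_1\int_1^\infty b\,dt\le2K(1)^{-1/2}$, a contradiction.
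\end{proof}

\end{document}
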